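\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P_2(X)}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{\Large\bf The heat flow as gradient flow of the entropy without curvature bounds: local and uniform case}
\author{Claude}
\date{Autonomous unpublished manuscript}
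\maketitle

\begin{abstract}
In this paper we identify the heat flow with the Wasserstein gradient flow of the entropy in metric measure spaces that are doubling and support a Poincar\'e inequality. No curvature bound and no group structure is required; in particular, we cover sub-Riemannian manifolds of any step.
We prove two theorems. When the assumptions hold only locally and the volume growth is at most Gaussian, the square root of the Fisher information is a strong upper gradient of the entropy, and the heat flow is the only curve of maximal slope for it. When they hold uniformly, this square root equals the metric slope at every measure of finite entropy, and an HWI inequality holds up to a constant.
Examples show that the first theorem is false in general metric measure spaces, and that without uniformity the second one fails already on the real line with a smooth weight.
\end{abstract}

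\noindent{\bf Keywords}: heat flow, entropy, Wasserstein gradient flow, continuity equation, superposition principle, sub-Riemannian manifold, Poincar\'e inequality.

\noindent{\bf 2020 AMS Subject classification:} 49Q22, 53C17, 35K05, 46E36.

\section{Introduction}

This paper concerns the relation between the heat equation and optimal transport in spaces without a lower Ricci bound. Jordan, Kinderlehrer and Otto~\cite{JKO} discovered that the heat flow in $\R^n$ is the steepest descent of the entropy for the Wasserstein distance $W_2$. Both objects make sense in a metric measure space $(X,d,m)$. The heat flow is the $L^2$-gradient flow of Cheeger's Dirichlet energy. A gradient flow of the entropy is a curve of probability measures satisfying De Giorgi's inequality
\begin{equation}\label{EDI}
\Ent(\mu_t)+\frac12\int_0^t|\dot\mu_s|^2ds+\frac12\int_0^t|\partial\Ent|^2(\mu_s)\,ds\le\Ent(\mu_0)\qquad\forall t>0,
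\end{equation}
where $|\dot\mu_s|$ and $|\partial\Ent|$ are the metric speed and the descending slope for $W_2$ (see the monograph~\cite{AGS08}). The problem is to decide when the heat flow solves~\eqref{EDI}, and when it is the only solution.

The answer is positive for Riemannian manifolds with Ricci curvature bounded below~\cite{Er}, for compact Finsler manifolds~\cite{OS}, for Alexandrov spaces~\cite{GKO} and, by the work of Ambrosio, Gigli and Savar\'e~\cite{AGS14}, for $CD(K,\infty)$ spaces; see also~\cite{LS} for semiconvex domains. In a general space, \cite[Theorems 7.6 and 8.5]{AGS14} reduce the problem to two properties: $(i)$ the squared slope coincides with the Fisher information, $(ii)$ the slope is an upper gradient of the entropy. In that paper both are deduced from the geodesic semiconvexity of the entropy.

This semiconvexity fails in every sub-Riemannian manifold that is not Riemannian~\cite{Ju21,RS}. Nevertheless, the two flows were identified by Juillet~\cite{Ju14} in the Heisenberg groups and by Ambrosio and Stefani~\cite{AS} in all Carnot groups; related entropic inequalities in groups are in~\cite{St}. These proofs rely on the group convolution, and they compute the slope under an extra assumption involving non-horizontal derivatives. For manifolds, Khesin and Lee~\cite{KL} obtained the correspondence in the smooth Otto calculus. As far as we know, the problem for~\eqref{EDI} has remained open on general sub-Riemannian manifolds, even compact ones, and more generally on doubling spaces with a Poincar\'e inequality.

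We solve it in these classes. Theorem~\ref{thm:loc} assumes only \emph{local} doubling and Poincar\'e inequalities, together with the growth condition of~\cite{AGS14}. It states that the square root of the Fisher information is a strong upper gradient. It also states that the heat flow is the unique solution of~\eqref{EDI} with the Fisher information in place of the squared slope. Theorem~\ref{thm:unif} assumes that the two inequalities hold \emph{uniformly} at small scales. It gives $(i)$ and $(ii)$, hence existence and uniqueness for~\eqref{EDI} itself. It applies to all compact sub-Riemannian manifolds, to all sub-Riemannian Lie groups and to every bi-Lipschitz deformation of them. The two cases are really different: in Appendix~\ref{app} we construct a smooth weight on $\R$ and a smooth initial datum for which~\eqref{EDI} has no solution.

One step of our proof resembles the way Mannucci, Marchi and Tchou~\cite[Appendix C]{MMT} treat the continuity equation of a Mean Field Game in the Heisenberg group, adapting~\cite[Chapter 8]{AGS08}. They average density and flux along the translations of a group, control the kinetic energy of the average by Jensen's inequality, and describe the solution by a measure on paths, so that uniqueness of trajectories is never needed. A metric measure space has no translations, but the group of \emph{time} translations still acts on its paths. We average along this group alone. (In~\cite{AS}, convolution in time is combined with convolution in space.) Since no regularity in space is gained, we are left with a density problem in a weighted Sobolev space at each fixed time. We solve it by cutting off the large values of the weight. The uniform case needs one more ingredient, a Gaussian sup-convolution of an approximate density.

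The plan is the following. Section~\ref{sec:prel} recalls the facts that we use, and Section~\ref{sec:main} states Theorem~\ref{thm:loc}. Section~\ref{sec:cont} studies the continuity equation, and Section~\ref{sec:proof} completes the proof of that theorem. Sections~\ref{sec:unif} and~\ref{sec:tools} deal with the uniform case: the first one deduces Theorem~\ref{thm:unif} from an entropy estimate, and the second one proves the estimate. The appendix contains two counterexamples.

\medskip\noindent\underline{Notations.}
Balls are open, and $\lambda B$ is the ball with the same center as $B$ and $\lambda$ times its radius. We write $\langle h\rangle_B$ for the $m$-average of $h$ on $B$ and $\|\cdot\|$ for the norm of $L^2(X,m)$. The Lipschitz constant of $u$ is $\Lip(u)$, and
$\lip u(x):=\limsup_{y\to x}|u(y)-u(x)|/d(x,y)$, with value $0$ at isolated points. The Lipschitz functions with compact support form the space $\Lip_c(X)$. The set $\PP$ of probability measures with finite second moment carries the distance $W_2$. We agree that $0\cdot\infty=0$.

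\section{Preliminaries: metric measure spaces}\label{sec:prel}

We always consider a metric space $(X,d)$ whose closed balls are compact, and a Radon measure $m$ with full support such that, for some $x_0\in X$ and $A>0$,
\begin{equation}\label{growth}
m(B(x_0,R))\le Ae^{AR^2}\qquad\forall R>0.
\end{equation}

\subsection{Sobolev functions, entropy and heat flow}

A function $f\in L^2$ belongs to $W^{1,2}$ if it is the $L^2$-limit of Lipschitz functions $u_n$ with $\sup_n\|\lip u_n\|<\infty$. Its minimal relaxed gradient is denoted by $|Df|$. We use the following facts from~\cite[Section 4.1]{AGS14}; the support and the bound in (S2) are obtained by cut-off and truncation.
\begin{itemize}
\item[(S1)] $W^{1,2}$ is a Banach space, and the seminorm $\|Df\|:=\||Df|\|$ is lower semicontinuous in $L^2$. If $f$ is locally Lipschitz and $f,\lip f\in L^2$, then $f\in W^{1,2}$ and $|Df|\le\lip f$.
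\item[(S2)] For $f\in W^{1,2}$ there are $u_n\in\Lip_c(X)$ with $|u_n|\le\|f\|_\infty$, $u_n\to f$ in $L^2$ and $\lip u_n\to|Df|$ in $L^2$.
\item[(S3)] If $f\in W^{1,2}$ and $\beta$ is Lipschitz with $\beta(0)=0$, then $\beta(f)\in W^{1,2}$ and $|D\beta(f)|\le|\beta'(f)||Df|$.
\end{itemize}
For $\mu=\rho m\in\PP$, the entropy and the Fisher information are
\[
\Ent(\mu):=\int\rho\log\rho\,dm,\qquad I(\mu):=4\|D\sqrt\rho\|^2 .
\]
Both are $+\infty$ if $\mu\not\ll m$, and $I(\mu)=+\infty$ if $\sqrt\rho\notin W^{1,2}$. As a function of $\rho\in L^1$, $I$ is convex and lower semicontinuous~\cite[Lemma 4.10]{AGS14}. By the Lusin--Souslin theorem, the map $\rho m\mapsto\rho\in L^1$ and the function $I$ are Borel.

By~\eqref{growth} we can fix $b>0$ such that $V:=b(1+d(x_0,\cdot))$ satisfies $\int e^{-V^2}dm\le1$. Consequently the negative part of $\rho\log\rho$ is integrable, $\Ent$ is lower semicontinuous on $\PP$, and
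\begin{equation}\label{entlow}
\Ent(\mu)\ge-\int V^2d\mu .
\end{equation}
When $\Ent(\mu)<\infty$, the slope is
\[
|\partial\Ent|(\mu):=\limsup_{W_2(\mu,\nu)\to0}\frac{(\Ent(\mu)-\Ent(\nu))_+}{W_2(\mu,\nu)} .
\]
The heat flow $H_t$ is the gradient flow of $\frac12\|Df\|^2$ in $L^2$. It is positively homogeneous, but possibly nonlinear. The following results of~\cite{AGS14} need no curvature assumption.
\begin{itemize}
\item[(F1)] $H_t$ preserves the order and contracts the $L^1$ distance, so it extends to $L^1$ (Theorem 4.16).
\item[(F2)] If $\mu_0=\rho_0m\in\PP$ and $\rho_0\in L^2$, then $\mu_t:=(H_t\rho_0)m$ is a locally absolutely continuous curve in $\PP$. Moreover $|\dot\mu_t|^2\le I(\mu_t)$ for a.e.\ $t$, and $\Ent(\mu_0)-\Ent(\mu_t)=\int_0^tI(\mu_s)ds$ (Theorem 4.20, Proposition 4.22 and Lemma 6.1).
\item[(F3)] If $\Ent(\mu)<\infty$, then $I(\mu)\le|\partial\Ent|^2(\mu)$ (Theorem 7.4).
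\end{itemize}
We also need the metric superposition principle of Lisini~\cite{Li}.
\begin{itemize}
\item[(F4)] If $\mu\in AC^2([0,T];\PP)$, there is a probability measure $\pi$ concentrated on $AC^2([0,T];X)$ such that $\gamma_t$ has law $\mu_t$ under $\pi$ for every $t$, and $\int|\dot\gamma_t|^2d\pi=|\dot\mu_t|^2$ for a.e.\ $t$.
\end{itemize}

\subsection{Discrete convolution}\label{sec:conv}

The doubling and Poincar\'e inequalities on a ball $B$ of radius $r$, with constants $C$ and $\lambda\ge1$, are
\begin{equation}\label{PI}
m(2B)\le Cm(B),\qquad \int_B|u-\langle u\rangle_B|^2dm\le Cr^2\int_{\lambda B}(\lip u)^2dm
\end{equation}
for all Lipschitz functions $u$. By (S2), the second one extends to $u\in W^{1,2}$, with $|Du|$ in place of $\lip u$.

We recall a standard construction. For $r>0$, let $\{x_j\}$ be a maximal $r$-separated subset of $X$. The balls $B_j:=B(x_j,r)$ cover $X$. Set $B_j^*:=5B_j$. Let $\{\psi_j\}$ be the partition of unity obtained by normalizing the functions $\min\{1,(2-d(x_j,\cdot)/r)_+\}$. For $h\in L^1_{loc}$ define the locally Lipschitz function
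\[
A_rh:=\sum_j\langle h\rangle_{B_j}\psi_j .
\]
Suppose that the doubling inequality holds, with a fixed constant, for the balls near $B_j$ with radius comparable to $r$. Then boundedly many $\psi_i$ are nonzero on $2B_j$. They are $C/r$-Lipschitz there, and the corresponding balls satisfy $B_i\subset B_j^*$ and $m(B_j^*)\le Cm(B_i)$. Hence, for all $c\in\R$ and $x,y\in2B_j$,
\begin{equation}\label{conv}
|A_rh(x)-c|\le C\langle|h-c|\rangle_{B_j^*},\qquad
|A_rh(x)-A_rh(y)|\le C\frac{d(x,y)}r\langle|h-c|\rangle_{B_j^*}.
\end{equation}
In the same situation, the balls $\Lambda B_j$ have bounded overlap for each fixed $\Lambda$.

\section{Definitions, assumptions and main results}\label{sec:main}

In the local case our hypotheses are the following.
\begin{itemize}
\item[(H1)] Closed balls are compact, $m$ has full support and~\eqref{growth} holds.
\item[(H2)] For every compact set $K$ there are $r_K>0$ and constants $C$, $\lambda$, depending on $K$, such that~\eqref{PI} holds on all balls with center in $K$ and radius less than $r_K$.
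\end{itemize}
Under (H2) the Lebesgue differentiation theorem holds. By~\eqref{conv}, $A_rh\to h$ at the Lebesgue points of $h$ as $r\to0$.

\begin{example}\label{ex:SR}
Let $X_1,\dots,X_N$ be smooth vector fields satisfying H\"ormander's condition on a connected manifold; their rank need not be constant. Let $d$ be the Carnot--Carath\'eodory distance, which we assume complete, and let $m$ be a smooth positive volume satisfying~\eqref{growth}. Then (H1) holds, and (H2) follows from~\cite{NSW,Je}. Moreover $|Df|^2=\sum_i(X_if)^2$ (see~\cite[Section 11]{HK} and~\cite{LLP}). Thus $H_t$ is the semigroup of the sub-Laplacian $-\sum_iX_i^*X_i$.
\end{example}

\begin{definition}
Let $\mu\in AC^2([0,T];\PP)$ for every $T>0$, with $\Ent(\mu_0)<\infty$. We call $\mu$ a \emph{metric gradient flow} if it satisfies~\eqref{EDI}, and a \emph{relaxed gradient flow} if
\begin{equation}\label{rEDI}
\Ent(\mu_t)+\frac12\int_0^t|\dot\mu_s|^2ds+\frac12\int_0^tI(\mu_s)\,ds\le\Ent(\mu_0)\qquad\forall t>0.
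\end{equation}
\end{definition}
By (F3), every metric gradient flow is a relaxed one.

\begin{theorem}\label{thm:loc}
Assume (H1) and (H2).
\begin{itemize}
\item[i)] Every absolutely continuous curve $\mu:[0,T]\to\PP$ satisfies
\begin{equation}\label{chain}
\Ent(\mu_0)\le\Ent(\mu_T)+\int_0^T\sqrt{I(\mu_t)}\,|\dot\mu_t|\,dt .
\end{equation}
\item[ii)] For every $\mu_0=\rho_0m\in\PP$ with finite entropy, $\mu_t=(H_t\rho_0)m$ is the unique relaxed gradient flow starting from $\mu_0$, and it satisfies~\eqref{rEDI} with equality. In particular, every metric gradient flow is a heat flow.
\end{itemize}
\end{theorem}

\begin{remark}
By restriction and time reversal, point i) says that $\sqrt I$ is a strong upper gradient of $\Ent$.
\end{remark}

\begin{remark}
Hypothesis (H2) is preserved when $m$ is replaced by $e^{-U}m$, with $U$ Borel and locally bounded. So the theorem also covers Fokker--Planck equations with discontinuous potentials, provided that $e^{-U}m$ satisfies~\eqref{growth}.
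\end{remark}

\section{The continuity equation}\label{sec:cont}

In this section we assume (H1) and (H2), and we consider a curve such that
\begin{equation}\label{finite}
\mu\in AC^2([0,T];\PP),\qquad\int_0^TI(\mu_t)\,dt<\infty .
\end{equation}
Then $\mu_t=\rho_tm$ for a.e.\ $t$. For $k\in\mathbb N$ we introduce the truncated entropy
\[
\cE_k(\rho):=\int U_k(\rho)\,dm,\qquad U_k(s):=\int_0^s\big(1+\max\{-k,\min\{\log\sigma,k\}\}\big)d\sigma .
\]
The function $U_k$ is convex, and $U_k'$ is bounded and Lipschitz. In particular $\cE_k$ is continuous in $L^1$.

\begin{theorem}\label{thm:cont}
Under~\eqref{finite}, $\mu_t=\rho_tm$ for every $t$, the map $t\mapsto\rho_t$ is continuous from $[0,T]$ to $L^1$, and
\begin{equation}\label{chaink}
|\cE_k(\rho_t)-\cE_k(\rho_s)|\le\int_s^t\sqrt{I(\mu_\tau)}\,|\dot\mu_\tau|\,d\tau\qquad\forall k\in\mathbb N,\quad 0\le s\le t\le T.
\end{equation}
\end{theorem}

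We give the proof after three lemmas. The first one is the counterpart of~\cite[Lemmas C.3 and C.4]{MMT} for the group of time translations. Let $\eta_\eps$ be a standard mollifier on $\R$, supported in $(-\eps,\eps)$. For $t\in(\eps,T-\eps)$ set
\[
\rho_t^\eps:=\int\eta_\eps(t-s)\rho_s\,ds,\qquad
v_\eps(t)^2:=\int\eta_\eps(t-s)|\dot\mu_s|^2ds,\qquad
I_\eps(t):=\int\eta_\eps(t-s)I(\mu_s)\,ds .
\]

\begin{lemma}\label{lem:moll}
The curve $t\mapsto\rho^\eps_t$ is of class $C^1$ in $L^1$. For every $t\in(\eps,T-\eps)$ we have $\int\partial_t\rho_t^\eps\,dm=0$, $I(\rho_t^\eps m)\le I_\eps(t)$ and
\begin{equation}\label{CE}
\Big|\int\varphi\,\partial_t\rho_t^\eps\,dm\Big|\le v_\eps(t)\Big(\int(\lip\varphi)^2\rho_t^\eps\,dm\Big)^{1/2}\qquad\forall\varphi\in\Lip_c(X).
\end{equation}
\end{lemma}
\begin{proof}
The derivative is the Bochner integral $\int\eta_\eps'(t-s)\rho_s\,ds$, which has zero mean. The bound on the Fisher information is Jensen's inequality for a convex and lower semicontinuous functional on $L^1$. Let $\pi$ be given by (F4). Integrating by parts along each path, we find
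\[
\int\varphi\,\partial_t\rho^\eps_t\,dm=\iint\eta_\eps'(t-s)\varphi(\gamma_s)\,ds\,d\pi=\iint\eta_\eps(t-s)(\varphi\circ\gamma)'(s)\,ds\,d\pi .
\]
We have $|(\varphi\circ\gamma)'(s)|\le\lip\varphi(\gamma_s)|\dot\gamma_s|$ for a.e.\ $s$. Under the probability measure $\eta_\eps(t-s)\,ds\,d\pi$, the point $\gamma_s$ has law $\rho^\eps_tm$ and $|\dot\gamma_s|^2$ has mean $v_\eps(t)^2$. The Cauchy--Schwarz inequality gives~\eqref{CE}.
\end{proof}

We want to test~\eqref{CE} with $U_k'(\rho_t^\eps)$, which is not Lipschitz. Property (S2) is not sufficient for this, because the weight $\rho^\eps_t$ may be unbounded. The next lemma provides cut-off functions of small weighted energy that remove the large values of the weight.

\begin{lemma}\label{lem:cut}
Let $f\in W^{1,2}$ be nonnegative and let $K$ be compact. For $L>0$ set $\chi_L(s):=(1-s/L)_+$ and $\chi_{L,r}:=A_r(\chi_L\circ f)$. Then $0\le\chi_{L,r}\le1$, $\chi_{L,r}\to\chi_L(f)$ a.e.\ as $r\to0$, and
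\[
\delta_K(L)^2:=\limsup_{r\to0}\int_Kf^2(\lip\chi_{L,r})^2dm\le C\int\min\{1,f/L\}^2|Df|^2dm,
\]
where $C$ depends on $K$ but not on $L$. In particular $\delta_K(L)\to0$ as $L\to\infty$.
\end{lemma}
\begin{proof}
Only the estimate needs a proof. We apply (H2) on a compact neighbourhood of $K$, take $r$ small, and consider the indices $j$ with $B_j\cap K\neq\emptyset$. Set
\[
c_j:=\langle f\rangle_{B_j^*},\quad\sigma_j^2:=\langle|f-c_j|^2\rangle_{B_j^*},\quad o_j:=\langle|\chi_L(f)-\chi_L(c_j)|\rangle_{B_j^*},\quad\kappa_j:=\min\{1,c_j/L\}.
\]
For all $s,c\ge0$ we have
\[
c\,|\chi_L(s)-\chi_L(c)|\le\min\{1,c/L\}\,|s-c| .
\]
For $c\le L$ this holds because $\chi_L$ is $1/L$-Lipschitz. For $c>L$ the left-hand side is $(c-sc/L)_+\le(c-s)_+$. Averaging, we get $c_jo_j\le\kappa_j\sigma_j$. Moreover $o_j\le1$ and $o_j\le L^{-1}\langle|f-c_j|\rangle_{B^*_j}\le2c_j/L$, so $o_j\le2\kappa_j$. By~\eqref{conv} and~\eqref{PI},
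\[
\int_{B_j}f^2(\lip\chi_{L,r})^2dm\le\frac C{r^2}o_j^2(c_j^2+\sigma_j^2)\,m(B_j^*)\le\frac C{r^2}\kappa_j^2\sigma_j^2\,m(B_j^*)\le C\kappa_j^2\int_{\lambda B_j^*}|Df|^2dm .
\]
We sum over $j$. The functions $\sum_j\kappa_j^2\mathbf 1_{\lambda B_j^*}$ are bounded by the overlap constant. If $x$ is a Lebesgue point of $f$, then $c_j\to f(x)$ as $r\to0$, uniformly over the indices with $x\in\lambda B_j^*$. Hence the upper limit of these functions is at most $C\min\{1,f/L\}^2$ a.e., and the reverse Fatou lemma concludes the proof.
\end{proof}

\begin{lemma}\label{lem:test}
Let $f\in W^{1,2}$ be nonnegative, $a\in L^1$ and $v\in[0,\infty)$. Assume that
$|\int\varphi a\,dm|\le v\|f\lip\varphi\|$ for all $\varphi\in\Lip_c(X)$. Then
\[
\Big|\int ua\,dm\Big|\le v\,\big\|f|Du|\big\|\qquad\forall u\in W^{1,2}\cap L^\infty .
\]
\end{lemma}
\begin{proof}
Let $M:=\|u\|_\infty$ and let $u_n$ be given by (S2). We may assume that $u_n\to u$ a.e. Set $\theta_R:=\min\{1,(2-d(x_0,\cdot)/R)_+\}$ and let $K$ be the closed ball of center $x_0$ and radius $2R$. The function $\varphi:=\theta_Ru_n\chi_{L,r}$ belongs to $\Lip_c(X)$, and
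\[
\lip\varphi\le\chi_{L,r}\lip u_n+M/R+M\mathbf 1_K\lip\chi_{L,r}.
\]
We insert it in the assumption and let $r\to0$. Dominated convergence and Lemma~\ref{lem:cut} give
\[
\Big|\int\theta_Ru_n\chi_L(f)\,a\,dm\Big|\le v\Big(\|f\chi_L(f)\lip u_n\|+\frac MR\|f\|+M\delta_K(L)\Big).
\]
The weight $f\chi_L(f)$ is bounded by $L$. Therefore, as $n\to\infty$, the first norm on the right tends to $\|f\chi_L(f)|Du|\|\le\|f|Du|\|$. It remains to let $L\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{remark}
In $\R^n$, Lemma~\ref{lem:test} is a form of the Markov uniqueness theorem of R\"ockner and Zhang~\cite{RZ}. For weighted Sobolev spaces on metric spaces, under integrability conditions on the weight and its inverse, see~\cite{APS}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Let $\cL\subset(0,T)$ be the set of the times at which $\mu_t\ll m$ and which are Lebesgue points of $t\mapsto\rho_t\in L^1$. It has full measure.

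\emph{Step 1: inequality~\eqref{chaink} holds for $s,t\in\cL$.}
Since $U_k'$ is bounded and Lipschitz and $\rho^\eps$ is $C^1$ in $L^1$, we have
\[
\frac d{dt}\cE_k(\rho^\eps_t)=\int U_k'(\rho_t^\eps)\,\partial_t\rho_t^\eps\,dm=\int\beta(f)\,\partial_t\rho_t^\eps\,dm,
\]
where $f:=\sqrt{\rho_t^\eps}$ and $\beta(s):=U_k'(s^2)-U_k'(0)$. The function $\beta$ is bounded and Lipschitz, $\beta(0)=0$ and $s|\beta'(s)|\le2$. By (S3) and Lemma~\ref{lem:moll},
\[
\big\|f|D\beta(f)|\big\|^2\le4\|Df\|^2\le I_\eps(t).
\]
Inequality~\eqref{CE} allows us to apply Lemma~\ref{lem:test} with $a=\partial_t\rho^\eps_t$, and we obtain
\[
\Big|\frac d{dt}\cE_k(\rho^\eps_t)\Big|\le v_\eps(t)\sqrt{I_\eps(t)} .
\]
We integrate between two points of $\cL$ and let $\eps\to0$. At these points $\rho^\eps\to\rho$ in $L^1$. Moreover $v_\eps\to|\dot\mu|$ and $\sqrt{I_\eps}\to\sqrt{I(\mu)}$ in $L^2_{loc}(0,T)$. This proves the step.

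\emph{Step 2: continuity in $L^1$.}
For a nondegenerate interval $J\subset[0,T]$ set
\[
\Omega(J):=\Big(\int_JI(\mu_t)\,dt\Big)^{1/2}\Big(\int_J|\dot\mu_t|^2dt\Big)^{1/2},
\]
and choose $\tau\in J\cap\cL$ such that $|J|\,I(\mu_\tau)\le\int_JI(\mu_t)dt$. Consider the curve $\nu_t:=(\mu_\tau+\mu_t)/2$. By the convexity of $W_2^2$ and of $I$, it satisfies~\eqref{finite}, with $|\dot\nu_t|\le|\dot\mu_t|$ and $\int_JI(\nu_t)dt\le\int_JI(\mu_t)dt$. Its set of Lebesgue points is again $\cL$, and $\nu_\tau=\mu_\tau$. Applying Step 1 to $\mu$ and to $\nu$, we get for $t\in J\cap\cL$
\[
\int\Big[\frac{U_k(\rho_\tau)+U_k(\rho_t)}2-U_k\Big(\frac{\rho_\tau+\rho_t}2\Big)\Big]dm\le\frac32\,\Omega(J).
\]
The integrand is nonnegative, and $U_k(s)\to s\log s$ as $k\to\infty$. Set $\bar\rho:=(\rho_\tau+\rho_t)/2$. Pinsker's inequality and Fatou's lemma yield
\[
\frac18\|\rho_t-\rho_\tau\|_{L^1}^2\le\frac12\int\Big[\rho_\tau\log\frac{\rho_\tau}{\bar\rho}+\rho_t\log\frac{\rho_t}{\bar\rho}\Big]dm\le\frac32\,\Omega(J).
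\]
Since $\Omega(J)\to0$ uniformly as $|J|\to0$, the map $t\mapsto\rho_t$ is uniformly continuous from $\cL$ to $L^1$. Its continuous extension to $[0,T]$ is the density of $\mu_t$ at every time, because $\mu$ is narrowly continuous. Finally, \eqref{chaink} extends to all $s,t$ by the continuity of $\cE_k$ in $L^1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:loc}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
i) Assume first~\eqref{finite}. Write $U_k(s)=s+p_k(s)-n_k(s)$, where
\[
p_k(s):=\int_0^s\min\{(\log\sigma)_+,k\}\,d\sigma,\qquad n_k(s):=\int_0^s\min\{(\log\sigma)_-,k\}\,d\sigma .
\]
Both functions increase with $k$, and $n_k(s)\le s+s(\log s)_-$. By monotone convergence, $\cE_k(\rho)\to\Ent(\rho m)\in(-\infty,+\infty]$ whenever $\rho m\in\PP$. Hence~\eqref{chain} follows from~\eqref{chaink}.

For a general curve, we may assume that the integral in~\eqref{chain} is finite and that $\mu$ is not constant. By~\cite[Lemma 1.1.4]{AGS08} we may also assume that $\mu$ is parametrized by arc length. Then $g(s):=\sqrt{I(\mu_s)}$ is integrable. The function $t(s):=\int_0^s(1+g)^{-1}$ has positive derivative a.e., so its inverse $s(t)$ is absolutely continuous. The curve $t\mapsto\mu_{s(t)}$ has speed $1+g(s(t))$, and
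\[
\int(1+g(s(t)))^2dt=\int(1+g(s))\,ds<\infty .
\]
Thus it satisfies~\eqref{finite}. Since~\eqref{chain} is invariant under this change of variable, point i) is proved.

ii) \emph{Existence.} For bounded $\rho_0$, inequality~\eqref{rEDI} is contained in (F2). In general set $\rho_0^n:=c_n\min\{\rho_0,n\}$, where $c_n\to1$ normalizes the mass, and $\mu_t^n:=(H_t\rho_0^n)m$. We have $\Ent(\mu_0^n)\to\Ent(\mu_0)$. Let $N_n(t):=(\int V^2d\mu_t^n)^{1/2}$. By (F2) and~\eqref{entlow}, for $s<t$,
\[
N_n(t)\le N_n(s)+b\,W_2(\mu^n_s,\mu^n_t)\le N_n(s)+b\sqrt{t-s}\,\big(C+N_n(t)\big),
\]
with $C$ independent of $n$. Iterating on intervals of length $1/(4b^2)$, we see that $N_n$ is bounded on every $[0,T]$, uniformly in $n$. By (F2) and~\eqref{entlow} again, $|\dot\mu^n|$ is bounded in $L^2(0,T)$.

By (F1), $c_n^{-1}H_t\rho_0^n$ increases to $H_t\rho_0$. Hence the densities converge in $L^1$ and the second moments converge, so $\mu_t^n\to\mu_t:=(H_t\rho_0)m$ in $\PP$ for every $t$. It follows that $\mu\in AC^2([0,T];\PP)$. The three terms on the left of~\eqref{rEDI} are lower semicontinuous along this sequence. Therefore $\mu$ is a relaxed gradient flow. By~\eqref{chain} and Young's inequality, equality holds in~\eqref{rEDI}.

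\emph{Uniqueness.} We use Gigli's convexity argument~\cite{Gi}. Let $\mu^1$ and $\mu^2$ be relaxed gradient flows starting from $\mu_0$, and suppose that $\mu^1_T\ne\mu^2_T$. Set $\nu_t:=(\mu_t^1+\mu_t^2)/2$. The squared speed and $I$ are convex, while $\Ent$ is strictly convex. Hence
\[
\Ent(\nu_T)+\frac12\int_0^T|\dot\nu_t|^2dt+\frac12\int_0^TI(\nu_t)\,dt<\Ent(\nu_0),
\]
which contradicts~\eqref{chain}. The last assertion follows from (F3).
\end{proof}

\section{The uniform case}\label{sec:unif}

We now compute the slope. In this section and in the next one we assume (H1) and the following stronger form of (H2).
\begin{itemize}
\item[(H2$'$)] There is $r_0\in(0,\infty]$ such that~\eqref{PI} holds, with fixed constants, on all balls of radius less than $r_0$. There is $C_0\ge1$ such that any two points $x,y$ are joined by a curve of length at most $C_0d(x,y)$.
\end{itemize}
The second requirement holds in every geodesic space. When $r_0=\infty$ it follows from the first one, by a theorem of Semmes (see~\cite[Section 17]{Ch}). From now on $C$ denotes constants depending only on those in (H2$'$). We set $r_1:=cr_0$, where $c>0$ is small in terms of $\lambda$, so that all the estimates of Section~\ref{sec:conv} that we use hold uniformly for $r<r_1$.

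\begin{theorem}\label{thm:unif}
Assume (H1) and (H2\/$'$).
\begin{itemize}
\item[i)] For all $\mu,\nu\in\PP$ with $I(\mu)<\infty$,
\begin{equation}\label{HWI}
\Ent(\mu)\le\Ent(\nu)+C\,W_2(\mu,\nu)\sqrt{I(\mu)}+r_1^{-2}\,W_2^2(\mu,\nu).
\end{equation}
The last term is absent when $r_0=\infty$.
\item[ii)] $|\partial\Ent|^2(\mu)=I(\mu)$ for every $\mu\in\PP$ with finite entropy.
\item[iii)] For every $\mu_0\in\PP$ with finite entropy, the heat flow is the unique metric gradient flow starting from $\mu_0$, and it satisfies~\eqref{EDI} with equality.
\end{itemize}
\end{theorem}

Up to the constants, \eqref{HWI} is the HWI inequality that Otto and Villani~\cite{OV} derived from curvature bounds.

\begin{corollary}
In the setting of Example~\ref{ex:SR}, suppose that the manifold is compact, or that it is a Lie group with left-invariant fields and a left Haar measure. Then the conclusions of Theorem~\ref{thm:unif} hold.
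\end{corollary}
\begin{proof}
The distance is geodesic. The constants in (H2) are uniform, by compactness or by left invariance.
\end{proof}

\begin{remark}
The hypotheses are invariant under bi-Lipschitz changes of the distance, and under multiplication of $m$ by a Borel function bounded between two positive constants. So the corollary extends to sub-Finsler structures, whose heat flow is nonlinear. The theorem also applies to the closure of every bounded Lipschitz domain of $\R^n$, with the Euclidean or the inner distance.
\end{remark}

Set $\omega(s):=(1+s^2)^{1/2}e^{-s^2/2}$. On $[0,\infty)$ this function decreases from $1$ to $0$, and $\omega(s)^2\le2e^{-s^2/2}$. For a continuous function $F$ we define
\[
S_rF(y):=\sup_{x\ne y}\frac{|F(x)-F(y)|}{d(x,y)}\,\omega\Big(\frac{d(x,y)}r\Big).
\]
The function $S_rF$ is lower semicontinuous, and $S_r$ is subadditive. Theorem~\ref{thm:unif} rests on the following proposition, which is proved in Section~\ref{sec:tools}.

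\begin{proposition}\label{prop:main}
Let $\mu=f^2m\in\PP$, with $f\in W^{1,2}$ nonnegative.
\begin{itemize}
\item[a)] For all $u\in\Lip_c(X)$, $0<r<r_1$ and $\nu\in\PP$,
\[
\Ent(\mu)\le\Ent(\nu)+\frac{W_2^2(\mu,\nu)}{r^2}+r^2\big(\|S_ru\|+C\|D(f-u)\|\big)^2 .
\]
\item[b)] For every $\eps>0$ there is $u\in\Lip_c(X)$ such that $\|D(f-u)\|\le\eps$ and $\limsup_{r\to0}\|S_ru\|\le\|Df\|+\eps$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
Write $W:=W_2(\mu,\nu)$ and $I:=I(\mu)$. We may assume that $W>0$.

i) Point a) with $u=0$ gives $\Ent(\mu)\le\Ent(\nu)+W^2/r^2+Cr^2I$ for all $r<r_1$. If $I>0$ and $W/\sqrt I<r_1^2$, we choose $r^2=W/\sqrt I$. Otherwise we let $r\to r_1$ and use $r_1^2I\le W\sqrt I$.

ii) By (F3), it suffices to prove that $|\partial\Ent|(\mu)\le\sqrt I=2\|Df\|$ when $I<\infty$. Let $\ell>\|Df\|$. By a) and b) there is $r_\ell>0$ such that
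\[
\Ent(\mu)\le\Ent(\nu)+W^2/r^2+r^2\ell^2\qquad\forall r<r_\ell,\quad\forall\nu\in\PP .
\]
When $W<\ell r_\ell^2$ we can choose $r^2=W/\ell$, and we obtain $\Ent(\mu)-\Ent(\nu)\le2\ell W$. Thus $|\partial\Ent|(\mu)\le2\ell$. We conclude by letting $\ell\to\|Df\|$.

iii) By ii), metric and relaxed gradient flows coincide, so Theorem~\ref{thm:loc} applies.
\end{proof}

\section{Tools for the uniform case: proof of Proposition~\ref{prop:main}}\label{sec:tools}

\subsection{Estimates for the discrete convolution}

Let $r<r_1$. By (H2$'$), every point of $kB_j$ is reached from $B_j$ by a chain of at most $Ck$ neighbouring balls $B_i$. Each ball has boundedly many neighbours, and their measures are comparable to its own. Hence $m(kB_j)\le C^km(B_j)$ for all integers $k\ge1$. In particular, the volume grows at most exponentially and
\begin{equation}\label{gauss}
\int\exp\Big(-\frac{d(y,B_j)^2}{2C_0^2r^2}\Big)dm(y)\le Cm(B_j).
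\end{equation}
By the Sobolev--Poincar\'e inequality of Haj\l asz and Koskela~\cite[Theorem 5.1]{HK}, there is $q>2$ such that every $h\in W^{1,2}$ satisfies
\begin{equation}\label{SP}
\big\langle|h-\langle h\rangle_{B_j^*}|^q\big\rangle_{B_j^*}^{1/q}\le Crg_j,\qquad\text{where }g_j^2:=\langle|Dh|^2\rangle_{5\lambda B_j^*}.
\end{equation}
We associate with $h$ the nonnegative functions $G$ and $\widetilde G$ defined by
\[
G^2:=\sum_jg_j^2\mathbf 1_{B_j},\qquad\widetilde G(y)^2:=\sum_jg_j^2\exp\Big(-\frac{d(y,B_j)^2}{2C_0^2r^2}\Big).
\]

\begin{lemma}\label{lem:est}
For $h\in W^{1,2}$ and $r<r_1$ we have:
\begin{itemize}
\item[(i)] $\|G\|\le\|\widetilde G\|\le C\|Dh\|$, and $G(x)^2e^{-d(x,y)^2/r^2}\le\widetilde G(y)^2$ for all $x,y\in X$;
\item[(ii)] $\langle|h-A_rh|^q\rangle_{B_j}\le C(rg_j)^q$ for every $j$, and $\|h-A_rh\|\le Cr\|Dh\|$;
\item[(iii)] $S_r(A_rh)\le C\widetilde G$.
\end{itemize}
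\end{lemma}
\begin{proof}
The bounded overlap gives $\sum_jg_j^2m(B_j)\le C\|Dh\|^2$. Then (i) follows from~\eqref{gauss} and from $d(y,B_j)\le d(x,y)$ for $x\in B_j$. Point (ii) follows from~\eqref{SP} and from~\eqref{conv} with $c=\langle h\rangle_{B_j^*}$.

The same two inequalities give $\lip A_rh\le Cg_j$ on $B_j$. Let $x\ne y$, and integrate along a curve of length at most $C_0d(x,y)$ joining them. We find an index $j$ such that $B_j$ meets the curve and
\[
|A_rh(x)-A_rh(y)|\le Cg_j\,d(x,y).
\]
Since $d(y,B_j)\le C_0d(x,y)$, we have $\omega(d(x,y)/r)^2\le2\exp(-d(y,B_j)^2/(2C_0^2r^2))$. This proves (iii).
\end{proof}

The next lemma goes back to Cheeger~\cite{Ch}. We include a short proof, in the spirit of~\cite{ACD}, which uses only small scales.

\begin{lemma}\label{lem:dens}
For $f\in W^{1,2}$ and $\eps>0$ there is $u\in\Lip_c(X)$ with $\|D(f-u)\|\le\eps$ and $\|\lip u\|\le\|Df\|+\eps$.
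\end{lemma}
\begin{proof}
Consider the quadratic forms $Q_r(h):=r^{-2}\sum_j\int_{B_j^*}|h-\langle h\rangle_{B_j^*}|^2dm$. By~\eqref{conv} and~\eqref{PI},
\[
\|\lip A_rh\|^2\le CQ_r(h),\qquad Q_r(h)\le C\|Dh\|^2 .
\]
Since $A_rh\to h$ in $L^2$, (S1) gives $\|Dh\|^2\le C\liminf_{r\to0}Q_r(h)$. Hence the limit of $Q_{1/n}$ along a free ultrafilter is a quadratic form comparable to $\|Dh\|^2$. So $W^{1,2}$ has an equivalent Hilbert norm, and it is reflexive.

The sequence $u_n$ in (S2) is bounded in $W^{1,2}$, so it converges weakly to $f$. By Mazur's lemma, suitable convex combinations of its tails converge strongly. Since $u\mapsto\|\lip u\|$ is convex and $\|\lip u_n\|\to\|Df\|$, one of these combinations has the required properties.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

We compare $\mu$ with a regularized density $\Phi$, and $\nu$ with a majorant $\phi$ of the Gaussian sup-convolution of $\Phi$. The use of Hopf--Lax convolutions in entropy-transport inequalities is due to Bobkov, Gentil and Ledoux~\cite{BGL}.

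\begin{proof}[Proof of Proposition~\ref{prop:main}]
a) Set $h:=f-u$, and let $g_j$, $G$, $\widetilde G$ be associated with $h$. Define
\[
F:=u+A_rh,\qquad\Phi:=F^2+r^2G^2,\qquad\phi:=F^2+r^2(S_rF)^2+r^2\widetilde G^2 .
\]
We have
\begin{equation}\label{dom}
S_ru(y)\le\Lip(u)\,\omega\big(d(y,\supp u)/r\big),
\end{equation}
and the right-hand side belongs to $L^2$ because the volume growth is at most exponential. By Lemma~\ref{lem:est}, the functions $\Phi$ and $\phi$ are integrable and
\begin{equation}\label{mass}
\int(\phi-\Phi)\,dm\le r^2\big(\|S_ru\|+C\|Dh\|\big)^2+Cr^2\|Dh\|^2 .
\end{equation}

\emph{Step 1.} We claim that
\begin{equation}\label{HL}
\Phi(x)\le e^{d(x,y)^2/r^2}\phi(y)\qquad\forall x,y\in X .
\end{equation}
This is clear for $x=y$. Otherwise set $s:=d(x,y)/r$ and $\xi:=|F(x)-F(y)|/d(x,y)$. By the Cauchy--Schwarz inequality,
\[
F(x)^2e^{-s^2}\le(|F(y)|+sr\xi)^2e^{-s^2}\le\omega(s)^2\big(F(y)^2+r^2\xi^2\big)\le F(y)^2+r^2S_rF(y)^2 .
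\]
Together with Lemma~\ref{lem:est}-(i), this gives~\eqref{HL}.

\emph{Step 2.} Let $\Psi(\alpha,\beta):=\alpha\log(\alpha/\beta)-\alpha+\beta\ge0$, with $\Psi(0,\beta):=\beta$ and $\Psi(\alpha,0):=+\infty$ for $\alpha>0$. We claim that
\begin{equation}\label{rel}
\int\Psi(f^2,\Phi)\,dm\le Cr^2\|Dh\|^2 .
\end{equation}
The function $t\mapsto\Psi(t^2,1)$ vanishes to second order at $t=1$, and $q>2$. Hence $\Psi(t^2,1)\le C(|t-1|^2+|t-1|^q)$ for all $t\ge0$.

At a point where $G>0$, set $z:=\sqrt\Phi$ and $\Delta:=|f-F|+rG$. We have $z\ge rG$ and $\Delta\ge rG$. Since $f\ge0$, we also have $|f-z|\le|f-|F||+rG\le\Delta$. Therefore
\[
\Psi(f^2,\Phi)=z^2\Psi(f^2/z^2,1)\le C(\Delta^2+\Delta^qz^{2-q})\le C\Delta^q(rG)^{2-q},
\]
and consequently
\[
\Psi(f^2,\Phi)\le Cr^2G^2+C|f-F|^q(rG)^{2-q}.
\]
Now $f-F=h-A_rh$, and $G\ge g_j$ on $B_j$. If $g_j>0$, Lemma~\ref{lem:est}-(ii) bounds the integral of the last term on $B_j$ by $Cr^2g_j^2m(B_j)$. If $g_j=0$, then $f=F$ a.e.\ on $B_j$. In this case the last term vanishes a.e.\ on $B_j\cap\{G>0\}$, and $\Psi(f^2,\Phi)=0$ a.e.\ on $B_j\cap\{G=0\}$. Summing over $j$, we obtain~\eqref{rel}.

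\emph{Step 3.} We may assume that $\nu=\sigma m$ has finite entropy. Let $\mathsf P$ be an optimal coupling of $\mu$ and $\nu$. By~\eqref{rel} and~\eqref{HL}, the numbers $f(x)$, $\Phi(x)$, $\phi(y)$ and $\sigma(y)$ are positive and finite for $\mathsf P$-a.e.\ $(x,y)$. Using~\eqref{HL} and $\log t\le t-1$, we get
\[
\log f(x)^2\le\log\sigma(y)+\log\frac{f(x)^2}{\Phi(x)}+\frac{d(x,y)^2}{r^2}+\frac{\phi(y)}{\sigma(y)}-1 .
\]
We integrate with respect to $\mathsf P$. Since $f^2\log(f^2/\Phi)=\Psi(f^2,\Phi)+f^2-\Phi$, we find
\[
\Ent(\mu)\le\Ent(\nu)+\frac{W_2^2(\mu,\nu)}{r^2}+\int\Psi(f^2,\Phi)\,dm+\int(\phi-\Phi)\,dm .
\]
Point a) follows from~\eqref{mass} and~\eqref{rel}, after increasing $C$.

b) Take $u$ as in Lemma~\ref{lem:dens}. For every $\delta>0$,
\[
S_ru(y)\le\max\Big\{\sup_{0<d(x,y)<\delta}\frac{|u(x)-u(y)|}{d(x,y)},\ \Lip(u)\,\omega(\delta/r)\Big\}.
\]
Hence $\limsup_{r\to0}S_ru\le\lip u$ pointwise. The functions $S_ru$ decrease as $r$ decreases, and they belong to $L^2$ by~\eqref{dom}. Dominated convergence gives $\lim_{r\to0}\|S_ru\|\le\|\lip u\|\le\|Df\|+\eps$.
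\end{proof}

\appendix
\section{On the role of the assumptions}\label{app}

\begin{proposition}
There is a compact geodesic space satisfying (H1) in which both assertions of Theorem~\ref{thm:loc} fail.
\end{proposition}
\begin{proof}
We use a classical degenerate weight. Let $X=\R/\mathbb Z$, let $\{q_k\}$ be dense in $X$, and let $m=w\,dx$ with
$1/w:=1+\sum_{k\ge1}2^{-k}/d(x,q_k)$.
Since $w^{-1/2}\le1+\sum_k2^{-k/2}d(x,q_k)^{-1/2}$, we have $w>0$ a.e.\ and $\log w\in L^1(dx)$.

On the other hand, $1/w$ is not integrable on any interval $J$. Consider the function that increases by $1$ across $J$ with derivative proportional to $\min\{1/w,n\}$. Its energy on $J$ is at most $(\int_J\min\{1/w,n\}dx)^{-1}$, which tends to $0$ as $n\to\infty$. Hence indicator functions of arcs have zero gradient. By density and lower semicontinuity, $|Df|=0$ for all $f\in L^2$. So $I(\mu)=0$ for every $\mu\ll m$.

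Let $\theta$ be a smooth probability density with respect to $dx$, and set $\nu_s:=\theta(x-s)dx$. Then
\[
g(s):=\Ent(\nu_s)=\int\theta\log\theta\,dx-\int\theta(x-s)\log w(x)\,dx
\]
is smooth. It is not constant for a suitable $\theta$, because $w$ is not constant. Since $|\dot\nu_s|\le1$, this contradicts~\eqref{chain}. Moreover, let $s(\cdot)$ solve $s'=-g'(s)$ with $g'(s(0))\ne0$. Then $t\mapsto\nu_{s(t)}$ and the constant curve $\nu_{s(0)}$ are two different solutions of~\eqref{rEDI}.
\end{proof}

\begin{proposition}
There are a finite measure $m=w\,dx$ on $\R$, with $w$ smooth and positive, and a measure $\mu_0\in\mathcal P_2(\R)$ with smooth bounded density and finite Fisher information, whose heat flow satisfies $|\partial\Ent|(\mu_t)=+\infty$ for all $t\ge0$. Thus (H1) and (H2) hold, but no metric gradient flow starts from $\mu_0$.
\end{proposition}
\begin{proof}
Given a smooth odd function $\varphi$ with $\varphi'>0$, $\varphi(1)=1/2$ and $\sup\varphi<1$, set
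\[
j(x):=\exp\Big(-\int_0^x\frac\varphi{\varphi'}\Big),\qquad w:=\frac j{\varphi'},\qquad\text{so that}\qquad(w\varphi')'=j'=-w\varphi .
\]
We construct $\varphi$ by induction on the intervals $[k,k+1]$, $k\ge1$, starting from $\varphi(x)=x/2$ on $[0,1]$. Once $\varphi$ is known on $[0,k]$, so is $j(k)$, and we choose
\[
0<r_k<\min\{\varphi'(k),\,64^{-k}j(k)^{1/2}\}.
\]
Let $J_k^-:=[k+r_k,k+2r_k]$ and $J_k^+:=[k+3r_k,k+4r_k]$. We extend $\varphi$ smoothly so that:
\begin{itemize}
\item $\varphi'=r_k$ on $J_k^\pm$, and $\varphi'\ge r_k$ on $[k,k+4r_k]$;
\item $\varphi$ increases by $8^{-k}$ across the gap between $J_k^-$ and $J_k^+$, and by at most $2\cdot8^{-k}$ on $[k,k+1]$;
\item $0<\varphi'<1$ outside the gap.
\end{itemize}
Then $j$ decays exponentially. For $x\ge1$ we have $-j'\le w\le-2j'$, so $m$ is finite and has finite second moment. The integral of $\varphi/\varphi'$ is at most $4$ on $[k,k+4r_k]$, and at least $1/2$ on each of $J_k^\pm$. Hence $m(J_k^\pm)\ge\eps_k:=cj(k)$, with an absolute constant $c>0$.

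Since $\int(\varphi')^2dm=\int j\varphi'dx\le2$, the function $\varphi$ is an eigenfunction of the generator, with eigenvalue $-1$. Therefore $\rho_t:=(1+e^{-t}\varphi)/m(\R)$ is a heat flow of probability densities with finite Fisher information. Let $\mu_t:=\rho_tm$.

Fix $t\ge0$ and set $\kappa_k:=e^{-t}8^{-k}/m(\R)$. Choose $A_k^\pm\subset J_k^\pm$ with $m(A_k^\pm)=\eps_k$, and define the probability density
\[
\sigma_k:=\rho_t+\frac{\kappa_k}4\big(\mathbf 1_{A_k^-}-\mathbf 1_{A_k^+}\big).
\]
We have $\inf_{A_k^+}\sigma_k\ge\sup_{A_k^-}\sigma_k+\kappa_k/2$ and $0<\sigma_k\le2/m(\R)$. By convexity,
\[
\Ent(\mu_t)-\Ent(\sigma_km)\ge\int(\rho_t-\sigma_k)\log\sigma_k\,dm\ge c'\kappa_k^2\eps_k,
\]
with $c'>0$ independent of $k$. On the other hand, $W_2(\mu_t,\sigma_km)\le3r_k(\kappa_k\eps_k)^{1/2}\to0$. The quotient of these two quantities is at least a positive constant times $8^{-3k/2}64^k$, which diverges. Thus the slope is infinite at every time, and the heat flow does not satisfy~\eqref{EDI}. By Theorem~\ref{thm:loc}, no other curve starting from $\mu_0$ does.
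\end{proof}

\end{document}
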